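# Fast Deterministic Kernel Density Estimation in High Dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Kernel density estimates, conditional density estimates and their cross-validated likelihoods all reduce to sums of kernel values. Tree and multipole methods approximate these sums with guaranteed error, at a cost exponential in the dimension. The methods known to be fast in high dimension are randomized. We show that for the Gaussian kernel, randomness is not needed. First, we compute all $n$ leave-one-out sums to small relative error, down to any inverse polynomial floor, in deterministic time $O(n^{2-\gamma})$ for some $\gamma>0$, in dimension up to $n^\gamma$. Second, we give a deterministic data structure, built in polynomial time, that answers every query of density at least $\mu$ with relative error $\epsilon$. For each $S>1$ it uses space $\mu^{-S}$ and query time $\mu^{-1/(12S)}$, up to factors polynomial in the dimension and $1/\epsilon$. We know of no earlier deterministic query bound below $1/\mu$. The best published randomized bound with space near $1/\mu$ is $\mu^{-0.173}$.

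## 1 Introduction

A kernel density estimate at a point $q$ is an average $F(q)$ of $n$ kernel values, one for each observation. A conditional density estimate is a ratio of two such averages. Scoring a bandwidth by cross-validation requires one average for each observation, so the direct method is quadratic. These averages can be very small, and they enter through ratios and logarithms. A useful approximation must therefore control relative error.

Holmes et al. (2007) accelerated the cross-validated likelihood with dual-tree recursion (Gray & Moore, 2000), using two kinds of error control. Their deterministic rule carries a guarantee. It gave speedups of up to 667, and it became very conservative as the dimension grew. Their sampling rule gives up the guarantee, and reached speedups of 3.8 million. This raises a basic question: in high dimension, must one accept a chance of error in order to be fast?

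The later theory has the same divide. The fast Gauss transform (Greengard & Strain, 1991) is deterministic and exponential in the dimension. Greedy coresets (Karnin & Liberty, 2019) are deterministic in any dimension, but a coreset that resolves densities of size $\mu$ needs on the order of $1/\mu$ points in the worst case. For leave-one-out sums $\mu$ is about $1/n$ or less, so nothing is saved.

Randomized hashing does much better. It achieves query time $\mu^{-1/2}$ (Charikar & Siminelakis, 2017) and then $\mu^{-0.173}$ with space near $1/\mu$ (Charikar et al., 2020). A recent manuscript, which we cite from memory by its title *Faster kernel density estimation via hashing based time–space tradeoffs*, reaches an exponent of about $0.05$ with space about $\mu^{-4.1}$. Repetition makes such structures correct on all queries with high probability (Cherapanamjeri et al., 2023), but their construction can still fail. Deterministic methods are known for related near neighbor problems (Indyk, 2000; Alman et al., 2020; Krauthgamer et al., 2026). These find a point, whereas a kernel sum must also account for a large mass of distant points.

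We answer the question in the negative for the Gaussian kernel.

- **Cross-validation.** Theorem 1 gives a deterministic, truly subquadratic algorithm for all leave-one-out sums, and hence for the cross-validated likelihood.
- **Queries.** Theorem 2 gives a deterministic data structure with space $\mu^{-S}$ and query time $\mu^{-1/(12S)}$ for every $S>1$. This query exponent is smaller than the randomized exponents above at the same space, and it tends to zero as $S$ grows. The price is polynomial preprocessing time.

Both results use a deterministically constructed family of projections, most of which preserve all distances from any given query to the data. The projections have constant distortion, which determines kernel values only to within polynomial factors. We use them only to locate points. Accuracy comes from low-degree polynomials, whose sums can be certified by Hilbert space norms.

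Several ingredients have earlier sources. Sampling each distance level and retrieving the sample by near neighbor search is due to Charikar et al. (2020). Our search tree adapts the cluster removal and asymmetric filters of Andoni and Razenshteyn (2015) and Andoni et al. (2017). The projections draw on derandomized embeddings (Engebretsen et al., 2002; Indyk, 2007), terminal embeddings (Narayanan & Nelson, 2019), and the use of medians over sketches (Cherapanamjeri & Nelson, 2020). Splitting off a part of a kernel that has small Hilbert norm also appears in work on streaming attention (Chen et al., 2026).

## 2 Kernel sums

For points $x_1,\dots,x_n\in\mathbb R^d$, write

$$K(x,q)=e^{-\|x-q\|^2},\qquad F(q)=\frac1n\sum_i K(x_i,q),\qquad A_i=\sum_{j\ne i}K(x_j,x_i).$$

Bandwidths are absorbed by rescaling coordinates. With Gaussian kernels, the double kernel conditional density estimator is a known multiple of a ratio of two such functions $F$. One is formed from the joint vectors and the other from the covariates alone. The cross-validated log likelihood of Holmes et al. (2007) is $\frac1n\sum_i\log A_i$ plus a known constant, with $A_i$ formed from the joint vectors.

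Running times count operations on real numbers, including floors, square roots and exponentials. We begin with a standard coreset construction (see Karnin & Liberty, 2019). A list may contain *blank* entries, whose kernel values are zero.

**Lemma 1** *For $\xi\in(0,1)$, one can compute in time $O(nd\,\xi^{-2}\log^2 2n)$ a list $X'$ and a number $c\in[1,2]$ such that $|F(q)-cF_{X'}(q)|\le\xi$ for all $q$. Here $F_{X'}$ is the kernel average over $X'$, and the length of $X'$ is a power of two that is $O(\xi^{-2})$.*

*Proof.* Write $K(x,q)=\langle\phi(x),\phi(q)\rangle$ with unit vectors $\phi(x)$. Pad the list with blanks until its length is a power of two, which gives the factor $c$.

To halve a block of $B$ entries, pair them up and consider the difference of the two vectors in each pair. Give each difference the sign that makes its inner product with the running sum nonpositive. The final sum has squared norm at most $B$. Keeping the positively signed entries therefore moves the block mean by at most $B^{-1/2}$. This takes time $O(B^2d)$.

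Repeatedly halve the list using blocks of size $\Theta(\xi^{-2}\log^2 2n)$, and use a single block once the list is shorter than that. Stop at length $\Theta(\xi^{-2})$. With suitable constants, the errors sum to at most $\xi/2$. □

## 3 Deterministic dimension reduction

A single linear map to a lower dimension cannot preserve distances from every possible query, since it has a kernel. We construct a small family of maps such that each query is served by a majority of them.

### 3.1 One reduction step

In this subsection $d=D\ell$ and $m=\lceil D^{3/4}\rceil\ell$, where $D$ exceeds a sufficiently large constant and $d\le e^{O(\ell)}$.

**Lemma 2** *Given a set $W$ of $e^{O(\ell)}$ vectors in $\mathbb R^d$, one can compute in polynomial time an $m\times d$ matrix $G$ with $GG^T=(d/m)I$ such that, for all $w,w'\in W$,*

$$|\langle Gw,Gw'\rangle-\langle w,w'\rangle|\le O(D^{-1/4})\|w\|\|w'\|.$$

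*Proof.* By polarization it suffices to preserve the norms of $e^{O(\ell)}$ unit vectors $w$. We choose orthonormal vectors $g_1,\dots,g_m$ in turn and take $\sqrt{d/m}\,g_r$ as the rows of $G$. Put

$$Y_r=d\langle g_r,w\rangle^2,\qquad U_r(w)=\sum_{r'\le r}(Y_{r'}-1),\qquad \Phi_r=\sum_w\cosh(\lambda U_r(w)),$$

where $\lambda=\sqrt{\ell/m}$. Then $\|Gw\|^2-1=U_m(w)/m$.

Suppose that $|U_{r-1}(w)|\le m$ for all $w$. Let $g_r$ be a normalized sum, with random signs, of an orthonormal basis of the complement of $g_1,\dots,g_{r-1}$. Then

$$EY_r=\frac{d-\sum_{r'<r}Y_{r'}}{d-r+1}=1\pm O(m/d).$$

Moreover $Y_r$ is the square of a sum of independent signs with variance at most 2, so $Ee^{Y_r/8}\le2$. It follows that

$$E\Phi_r\le\Phi_{r-1}\exp\big(O(\lambda m/d+\lambda^2)\big).$$

We fix the signs one at a time by conditional expectations, and obtain the same bound for $\Phi_r$. These expectations can be computed in polynomial time. Indeed $Y_r\le d$, so $O(d)$ terms of the series for $e^{\pm\lambda Y_r}$ give exponentially small relative error, and the moments of a sum of independent signs can be computed one summand at a time.

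The resulting bound on $\Phi_r$ gives $|U_r(w)|/m=O(\sqrt{\ell/m}+m/d)=O(D^{-1/4})$. This continues the induction and proves the lemma. □

**Lemma 3** *Given a set $V$ of $e^{O(\ell)}$ unit vectors, one can compute in polynomial time a family of $O(d^3)$ matrices $\Pi$ of size $m\times d$, with the following properties for some $\xi=O(D^{-1/32})$. Every $\Pi$ satisfies $|\|\Pi v\|^2-1|\le\xi$ for all $v\in V$. For every unit vector $u\in\mathbb R^d$, all but a fraction $\xi$ of the matrices satisfy*

$$|\|\Pi u\|^2-1|\le\xi\qquad\text{and}\qquad\max_{v\in V}|\langle\Pi u,\Pi v\rangle-\langle u,v\rangle|\le\xi.$$

*Proof.* Let $\Sigma$ range over $O(d^2)$ diagonal sign matrices whose entries are 4-wise independent. The family consists of the matrices $G_r\Sigma$ for $r\le\lceil\sqrt D\rceil$. Write $E_\Pi=\Pi^T\Pi-I$.

Choose the $G_r$ in order. To obtain $G_r$, apply Lemma 2 to the coordinate vectors, all vectors $\Sigma v$, and all vectors $\Sigma E_{\Pi'}v$ for which $\Pi'$ uses an earlier index. The assertion about $\|\Pi v\|$ follows at once. Since $GG^T=(d/m)I$, it also gives $\|E_\Pi v\|=O(\sqrt{d/m})=O(D^{1/8})$.

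If $\Pi$ and $\Pi'$ use different indices $r$, the choice of the later matrix gives

$$|\langle E_{\Pi'}v',E_\Pi v\rangle|=O(D^{-1/4}D^{1/8})=O(D^{-1/8}).$$

Pairs with the same index form a fraction at most $D^{-1/2}$ of all pairs, and their inner products are $O(D^{1/4})$. So for *any* choice of vectors $v_\Pi\in\pm V$, the average of $E_\Pi v_\Pi$ over the family has norm $O(D^{-1/16})$. Choose $v_\Pi$ to maximize $\langle u,E_\Pi v\rangle$. Then the average of $\max_v|\langle u,E_\Pi v\rangle|$ is $O(D^{-1/16})$, and Markov's inequality gives the last assertion.

Finally, every entry of $G_r^TG_r-I$ is $O(D^{-1/4})$. By 4-wise independence, the mean of $(\|G_r\Sigma u\|^2-1)^2$ over $\Sigma$ is $O(D^{-1/2})$. Another application of Markov's inequality completes the proof. □

### 3.2 Projections that serve every query

**Lemma 4** *Fix $\delta\in(0,1/2)$, and let $\ell=\lceil\ln(2nd)\rceil$. In polynomial time one can compute $T\le d^{O(1)}\ell^{O(\log\ell)}$ matrices with $m=O_\delta(\ell)$ rows such that the following holds. For every $q\in\mathbb R^d$, at least two thirds of them satisfy*

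$$(1-\delta)\|x_i-q\|\le\|\Pi(x_i-q)\|\le(1+\delta)\|x_i-q\|\quad\text{for all }i.$$

*Proof.* Let $V$ consist of the normalized nonzero differences of data points, and pad $d$ to a multiple of $\ell$. Apply Lemma 3, and then apply it again to the normalized image of $V$ under each resulting matrix. Continue until $D$ falls below a large constant depending on $\delta$.

There are $O(\log\ell)$ rounds, and $\log D$ decreases geometrically, which gives the bound on $T$. The values of $\xi$ in the rounds have a sum $\xi_0$ that can be made as small as we please. For each $u$, all but a fraction $\xi_0$ of the composed maps preserve $\|u\|^2$, and all $\|v\|^2$ and $\langle u,v\rangle$, with errors $O(\xi_0)$ times the corresponding products of norms.

Let $x_0$ be a data point nearest to $q$, and take $u=q-x_0$. Then $q-x_i=u+(x_0-x_i)$, where $\|u\|\le\|q-x_i\|$ and $\|x_0-x_i\|\le2\|q-x_i\|$. Expanding the square gives an error of $O(\xi_0)\|q-x_i\|^2$. □

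We always round a projected query $\Pi q$ to the nearest point $z$ of the grid $(\delta/\sqrt m)\mathbb Z^m$. For at least two thirds of the projections,

$$\big|\|\Pi x_i-z\|-\|x_i-q\|\big|\le\delta(\|x_i-q\|+1)\quad\text{for all }i.\tag{1}$$

By a volume comparison, a ball of radius 2 contains at most $O(1/\delta)^m$ grid points. They can be listed one coordinate at a time. Thus only polynomially many rounded queries lie near the data.

## 4 Fast cross-validated likelihood

We replace the kernel by a signed combination of Gaussians with very small total weight. The replacement is accurate for distant pairs, and its small weight allows a small coreset. Near pairs are corrected individually. The required polynomial is the classical Chebyshev approximation to a monomial (Newman & Rivlin, 1976).

**Lemma 5** *Let $L$ be a positive integer, $\mu=e^{-L}$, $\delta\in(0,1)$ and $u_0=e^{-(1-\delta)}$. There is an explicit polynomial $p$ of degree at most $\lceil2\sqrt\delta L\rceil$ such that $|p(u)-u^L|\le2\mu^{1+3\delta}$ on $[0,u_0]$. The absolute values of its coefficients sum to at most $B=14\mu^{1-7\sqrt\delta}$.*

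*Proof.* Let $Y$ be half the sum of $2L$ independent signs, and let $T_j$ be the Chebyshev polynomials. Substituting $u=u_0\cos^2\varphi$ shows that

$$u^L=u_0^L\,E\,T_{|Y|}(2u/u_0-1).$$

Define $p$ by dropping the terms with $|Y|>D=\lceil2\sqrt\delta L\rceil$. By Hoeffding's inequality, the error on $[0,u_0]$ is at most $2u_0^Le^{-D^2/L}\le2\mu^{1+3\delta}$. The Chebyshev recurrence bounds the coefficient sum of $T_j(2u/u_0-1)$ by $14^j$, and $u_0^L14^D\le B$. □

**Theorem 1** *For every $C>0$ there is $\gamma>0$ with the following property. If $d\le n^\gamma$ and $n^{-\gamma}\le\epsilon\le1$, a deterministic algorithm computes in time $O(n^{2-\gamma})$ numbers $\hat A_i\ge0$ such that*

$$|\hat A_i-A_i|\le\epsilon(A_i+n^{-C})\quad\text{for every }i.$$

*Proof.* Write $a_i=A_i/n$. We proceed in stages $L=0,1,\dots,\lceil(C+1)\ln n\rceil$, with $\mu=e^{-L}$. Initially all indices are active, and at each stage the active indices satisfy $a_i\le\mu$.

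In a stage we estimate each active $a_i$ to within $\epsilon\mu/20$. If the estimate is at least $\mu/4$, it has relative error at most $\epsilon$, and we retire the index. Otherwise $a_i\le\mu/e$, as the next stage requires. For indices that survive all stages, the last estimate is accurate enough, and negative estimates are replaced by zero.

It remains to implement a stage. The term $K(x_i,x_i)=1$ can be subtracted exactly, so we estimate $F(x_i)$. If $\mu\ge n^{-1/4}$, Lemma 1 does this in time $n^{3/2+O(\gamma)+o(1)}$.

Suppose that $\mu<n^{-1/4}$. Divide all coordinates by $\sqrt L$, so that the kernel becomes $e^{-L\|x-q\|^2}$. Fix $\delta>0$ with $14\sqrt\delta\,(C+2)\le1/2$, take $p$ from Lemma 5, and put

$$\tilde K(x,q)=p\big(e^{-\|x-q\|^2}\big).$$

This is a combination of $O(\log n)$ Gaussian kernels, including a constant, with total weight at most $B$. Apply Lemma 1 to each of them with $\xi=\epsilon\mu/(40B)$. Since $\xi^{-2}=O(\epsilon^{-2}\sqrt n)$, we obtain all the averages $\frac1n\sum_j\tilde K(x_j,x_i)$ to within $\epsilon\mu/40$ in time $n^{3/2+O(\gamma)+o(1)}$.

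Call a pair *near* if its squared distance is at most $1-\delta$. For every other pair, $|K-\tilde K|\le2\mu^{1+3\delta}$. This is at most $\epsilon\mu/40$ when $\gamma<\delta/2$ and $n$ is large. So it suffices to list the near pairs for each active $i$ and add their exact corrections $K-\tilde K$.

Split the data into groups of size $s=\lceil n^\beta\rceil$. Apply Lemma 4 to each group with distortion $\delta'=\delta/20$. For each projection, store in sorted order the grid points within distance $\sqrt{1-\delta}+2\delta'$ of the projected group. This takes time $(sd)^{O_\delta(1)}$ per group. Choose $\beta\le\delta/16$ small enough that the total is $O(n^{3/2})$ whenever $\gamma\le\beta$.

For an active $x_i$, scan a group if a majority of its projections send $x_i$ to a stored grid point. By (1), every group containing a near point is scanned. Conversely, every scanned group contains a point at squared distance at most $1-\delta/2$ from $x_i$. Each such point has kernel value at least $\mu^{1-\delta/2}$. Since $a_i\le\mu$, there are at most $1+n\mu^{\delta/2}\le1+n^{1-\delta/8}$ of them.

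The lookups and scans therefore take total time

$$\big(n^2/s+s\,n^{2-\delta/8}\big)d^{O(1)}n^{o(1)}\le n^{2-\beta+O(\gamma)+o(1)}.$$

Taking $\gamma$ sufficiently small proves the theorem. □

For $\epsilon\le1/2$, Theorem 1 determines $\frac1n\sum_i\log(A_i+n^{-C})$ to within $2\epsilon$. Whenever all $A_i\ge n^{-C}$, it determines the cross-validated log likelihood itself to within $O(\epsilon)$.

## 5 Fast density queries

We now turn to queries that are not known in advance. Throughout this section $L=\ln(1/\mu)$, and coordinates are scaled so that $K(x,q)=e^{-L\|x-q\|^2}$. We assume that $L$ is large compared with all fixed constants. We also assume that $n$ is a power of two, allowing blanks, and that $nd\le e^{4L}$. These assumptions are justified in Section 5.4.

### 5.1 Sampling with deterministic bounds

Fix a small constant $\delta=1/J$, with $J$ an integer, and one projection $\Pi$ from Lemma 4. Its target dimension is $m=O(L)$. Let $Z$ be the set of grid points within distance 2 of the projected data, so that $|Z|=e^{O(L)}$. For a grid point $z$ and $1\le j\le2J$, define the *level*

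$$X_j(z)=\{x_i:(j-1)\delta\le\|\Pi x_i-z\|^2<j\delta\}.$$

Let $p_j=|X_j(z)|/n$, and let $F_j(q)$ be the contribution of this level to $F(q)$. If $(q,z)$ satisfies (1), then

$$\|x-q\|\le2\quad\text{and}\quad\big|\|x-q\|^2-j\delta\big|\le12\delta\qquad\text{for }x\in X_j(z).\tag{2}$$

In particular $p_je^{-j\delta L}\le e^{12\delta L}F_j(q)$. Points outside all the levels contribute at most $e^{-3L/2}$ to $F(q)$.

Infinitely many queries round to the same $z$, and their kernel values differ by polynomial factors. One sample can nevertheless serve them all.

**Lemma 6** *There is $\kappa$ with $\delta\le\kappa=O(\delta\log(1/\delta))$ for which the following holds. For each $0\le i\le J$, one can compute in time $e^{O(L)}$ a list $P_i$ of $N_i=\lceil e^{(i\delta+\kappa)L}\rceil$ data entries such that, for all $j$ and all $(q,z)$ satisfying (1),*

$$\Big|\frac1{N_i}\sum_{x\in P_i\cap X_j(z)}K(x,q)-F_j(q)\Big|\le e^{-3\delta L}\big(F_j(q)+e^{-(i+j)\delta L}\big),\tag{3}$$

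$$|P_i\cap X_j(z)|\le N_i(2p_j+e^{-i\delta L}).\tag{4}$$

*Proof.* By (2), we need only consider nonempty levels of diameter at most 4. These all have $z\in Z$. Fix such a level and a point $x_0$ in it, and set

$$\chi(x)=(1,\ x-x_0,\ \|x-x_0\|^2).$$

This vector has norm at most 17 on the level. Write $K(x,q)=e^{-j\delta L}e^{\psi(x)}$. Then

$$\psi(x)=\langle\theta,\chi(x)\rangle,\qquad\theta=L\big(j\delta-\|x_0-q\|^2,\ 2(q-x_0),\ -1\big).$$

By (2), $\|\theta\|\le5L$, and $|\psi|\le12\delta L$ on the level. The Taylor polynomial of $e^\psi$ of degree $D=\lceil120\delta L\rceil$ therefore has error at most $e^{-D}$ there.

On the level, define

$$\Phi(x)=(D+1)^{-1/2}\bigoplus_{r=0}^D(\chi(x)/17)^{\otimes r},$$

and put $\Phi=0$ elsewhere. This map does not depend on $q$, and $\|\Phi\|\le1$. The Taylor polynomial is a linear functional of $\Phi(x)$, with norm at most

$$B=\sqrt{D+1}\sum_{r\le D}\frac{(85L)^r}{r!}\le\sqrt{D+1}\,(85eL/D)^D=e^{O(\delta\log(1/\delta))L}.$$

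Let $\Delta$ be the norm of the difference between the means of $\Phi$ over $P_i$ and over the data. We require

$$\Delta\le B^{-1}e^{-20\delta L}(p_j+e^{-i\delta L}).\tag{5}$$

The coordinate $r=0$ then gives (4). The left side of (3) is at most

$$e^{-j\delta L}\big(B\Delta+e^{-D}(3p_j+e^{-i\delta L})\big)\le2e^{-20\delta L}e^{-j\delta L}(p_j+e^{-i\delta L}),$$

and (3) follows from (2).

To enforce (5), draw the entries of $P_i$ uniformly and $2k$-wise independently. Expand $E(N_i\Delta)^{2k}$ in the centered summands. Terms in which some summand occurs only once vanish. A term with $s\le k$ distinct summands is $O_k(p_j^s)$. Hence

$$E\Delta^{2k}\le O_k(1)\Big(\frac{N_ip_j+1}{N_i^2}\Big)^k\le O_k(1)\,e^{-k\kappa L}(p_j+e^{-i\delta L})^{2k}.$$

Choose $\kappa$ so that $e^{\kappa L}\ge B^2e^{41\delta L}$. Then (5) fails with probability $O_k(e^{-k\delta L})$. For a large constant $k$, a union bound covers all $e^{O(L)}$ levels.

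Polynomials of degree less than $2k$ over a binary field generate such samples from $O(L)$ random bits. We try every seed. Condition (5) can be checked in polynomial time, since inner products of the vectors $\Phi(x)$ are explicit polynomials in inner products of the vectors $\chi(x)$. □

### 5.2 Choice of filters

To evaluate the sum in (3), we must retrieve the sampled points near $z$. We will filter points by their inner products with Gaussian vectors. The following lemma supplies the thresholds.

**Lemma 7** *Let $S\ge1$, $\omega>0$, $f=9/(112S)$, and $\rho=2v/(1+v^2)$ with $0\le v<1$. Put*

$$a=\sqrt{S\omega},\quad b=\frac{(1+v)^2}4\sqrt{\frac\omega S},\quad u=\frac{b+\rho a}{\sqrt{1-\rho^2}},\quad w=\frac{a+\rho b}{\sqrt{1-\rho^2}},$$

*and $E=u^2+a^2=w^2+b^2$. Let $\pi(\rho')$ be the probability that two standard normals with correlation $\rho'$ are at least $\sqrt2u$ and $\sqrt2w$, respectively. Then:*

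1. $b^2\le f(\omega+u^2)$.
2. $\pi(\rho')\le\exp\big(-w^2-\omega(\rho-\rho')_+/(1-\rho)\big)$ *for all* $\rho'$.
3. $\pi(\rho')\ge\exp\big(-E-O_\rho(\sqrt E+1)\big)$ *for* $\rho'\ge\rho$.

*Proof.* We have $4ab=(1+v)^2\omega$, so

$$u^2\ge\frac{4\rho ab}{1-\rho^2}=\omega\,\frac{2v(1+v^2)}{(1-v)^2}.$$

Consequently

$$\frac{b^2}{\omega+u^2}\le\frac1{16S}\cdot\frac{(1+v)(1-v^2)^2}{1-v+2v^2}.$$

The numerator of the last fraction is at most $1+v-2v^2\le9/8$, and the denominator is at least $7/8$. This proves the first claim.

The second claim is immediate if $\rho'\ge\rho$ or $\rho'=-1$. Otherwise $u-\rho'w$ and $w-\rho'u$ are nonnegative, so the bivariate Chernoff bound gives

$$-\ln\pi(\rho')\ge w^2+\frac{(u-\rho'w)^2}{1-\rho'^2}=w^2+\frac{(b+a\lambda)^2}{1-\lambda^2},\qquad\lambda=\frac{\rho-\rho'}{1-\rho\rho'}.$$

Now $(b+a\lambda)^2\ge\omega(1+v)^2\lambda$ and $(1+v)^2=(1+\rho)(1+v^2)$. Also $(1+v^2)(1-\rho\lambda)-(1-\lambda^2)=(v-\lambda)^2\ge0$. Therefore

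$$\frac{(b+a\lambda)^2}{1-\lambda^2}\ge\omega\frac{(1+\rho)\lambda}{1-\rho\lambda}=\omega\frac{\rho-\rho'}{1-\rho}.$$

For the third claim, $\pi$ is nondecreasing in $\rho'$ (Slepian, 1962). At correlation $\rho$, the density at the corner of the quadrant is a constant times $e^{-E}$. Integrating over the adjacent unit square gives the bound. □

### 5.3 Retrieving the sample

For a list $P$ in $\mathbb R^m$ and a squared radius $t$, the difficulty of a query $z$ is measured by

$$\Psi(z)=1+\sum_{y\in P}e^{-L(\|y-z\|^2-t)_+}.$$

Call $y$ a *target* if $\|y-z\|^2\le t$.

**Lemma 8** *Fix $S\ge1$ and $0<\eta\le t\le1$, and let $f=9/(112S)$ and $m=O(L)$. Suppose we are given a nonempty list $P$ of at most $e^{2L}$ points, a set $Z$ of $e^{O(L)}$ points, and $1\le\Psi_0\le e^L$. In deterministic time $e^{O(L)}$ one can build a structure of size $|P|e^{(St+O(\eta))L}$ with these properties.*

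1. *On any input $z$, it stops within time $\Psi_0(|P|e^{tL})^fe^{O(\eta)L}$ and either reports failure or returns a set of targets.*
2. *If $z\in Z$ and it does not report failure, it returns all targets.*
3. *If $z\in Z$ and $\Psi(z)\le\Psi_0$, it does not report failure.*

*The constants in $O(\eta)$ are absolute.*

*Proof.* We construct a randomized structure that uses only $O(L)$ random bits, and then search over its seeds.

**Roots.** Partition $\mathbb R^m$ into cubes of side $s=2\Lambda/\sqrt m$, where $\Lambda\ge1$ is a constant. Shift each coordinate independently by one of $I$ equally spaced amounts. Each nonempty cube is the root of a tree and lies in a ball of radius $\Lambda$. The query enumerates the cubes within distance 1 of $z$, one coordinate at a time.

The number of these cubes is at most $e^{\eta L}\sum e^{-\eta L\,\mathrm{dist}^2(z,\text{cube})}$, and this sum factors over coordinates. Comparing each factor with an integral bounds its mean by $1+s^{-1}\sqrt{\pi/(\eta L)}+1/I$. For large constants $\Lambda$ and $I$, the expected number of cubes is therefore at most $e^{2\eta L}$.

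**Parameters.** Put

$$r_0=\frac\eta{16\Lambda},\qquad\rho_0=\frac\eta{16\Lambda^2},\qquad C_1=\frac{6S}{\rho_0}.$$

Next choose $\alpha>0$ sufficiently small in terms of these constants. Choose $H$ with $\Lambda(1-\alpha^2)^{H/2}\le r_0$, and then an integer $k\ge10C_1(H+1)/\eta$. Set

$$\omega=tL/k,\qquad\sigma=\eta L/k,\qquad\tau=\tfrac14e^{-C_1L/k}.$$

Let $\rho$ range over the multiples of $\alpha$ in $[0,1-\rho_0]$. For each $\rho$, take $a,b,u,w,E$ from Lemma 7 and let $M=\lceil e^{E+\sigma}\rceil$. We have $E+2\omega/\rho_0\le C_1L/k$, and $u,w=\Omega(\sqrt L)$.

For each depth $h<k$ and each $\rho$, draw $M$ pairwise independent *filter vectors*, using independent seeds at different depths. Their common distribution is a discretized Gaussian, obtained as follows. Round a standard Gaussian vector to a grid with a small constant spacing, discard the region of norm greater than a large multiple of $\sqrt L$, and round the remaining probabilities to $O(L)$ bits.

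Only $e^{O(L)}$ grid points remain, so all the seeds together have $O(L)$ bits. For any prescribed constant $\nu>0$, a filter vector can be coupled to lie within $\nu\sqrt L$ of a Gaussian vector, except with probability $e^{-L}$. This perturbs the thresholds by an arbitrarily small relative amount. The exponents in Lemma 7 are homogeneous in the thresholds. We choose $\nu$ last, so that the resulting change in each exponent below is at most $\sigma/20$.

**Nodes.** A node consists of a nonempty list $A$, a ball with center $c$ and radius $r$ containing it, and a depth $h$. Roots have depth zero. Write $\hat y$ for the unit direction from $c$ to $y$, chosen arbitrarily if $y=c$.

Split $A$ into shells of thickness $\alpha$, with outer radii $R=r,r-\alpha,\dots$. A shell is a *leaf* if $R\le r_0$ or $h=k$. Every other shell is processed in two steps.

First, fix an $\alpha$-net of the unit sphere of size $e^{O(L)}$. While some net direction $e$ has $\langle\hat y,e\rangle\ge2\alpha$ for at least a fraction $\tau$ of the remaining points, remove those points. They form a *cluster child* at the same depth, with center $c+\alpha Re$ and radius $R\sqrt{1-\alpha^2}$. A shell has at most $e^{2C_1L/k}$ cluster children, and a path contains at most $H$ cluster steps. The *remainder* $A'$ satisfies

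$$|\{y\in A':\langle\hat y,e\rangle\ge3\alpha\}|\le\tau|A'|\quad\text{for every unit vector }e.\tag{6}$$

Second, for each $\rho$ and each of its filter vectors $g$ at depth $h$, form

$$A_g=\{y\in A':\langle g,\hat y\rangle\ge\sqrt2u\}.$$

Keep $A_g$ if $0<|A_g|\le|A'|e^{-u^2+\sigma}$. It is then a *filter child*, with center $c$, radius $R$ and depth $h+1$. The query procedure is Algorithm 1.

---

**Algorithm 1** Search of a node $(A,c,r,h)$ for a query $z$

1. Set $Q=\|z-c\|$. If $Q>r+1$, return.
2. For each shell, with outer radius $R$, set $\Gamma=(R^2+Q^2-t)/2$ and do the following.
   - If $\Gamma>RQ+3\Lambda\alpha$, skip the shell.
   - Otherwise, if the shell is a leaf, scan it for targets.
   - Otherwise, search all its cluster children and treat its remainder as in step 3.
3. If $\Gamma\le\eta/4$, scan the remainder. Otherwise set $\rho^*=(\Gamma-3\Lambda\alpha)/(RQ)$, and take the largest available $\rho\le\rho^*$. Search the filter children for this $\rho$ that have $\langle g,\hat z\rangle\ge\sqrt2w$.

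---

**Geometry.** For $y$ in the shell, write $\rho'=\langle\hat y,\hat z\rangle$. The cosine rule gives

$$\|y-z\|^2-t=2\Gamma-2RQ\rho'\pm6\Lambda\alpha.\tag{7}$$

Thus no target is skipped, and at a filter step every target has $\rho'\ge\rho^*\ge\rho$.

We claim that at a filter step every $y\in A'$ satisfies

$$(\|y-z\|^2-t)_+\le t\,\frac{(\rho-\rho')_+}{1-\rho}+\eta.\tag{8}$$

Note that $2RQ\le4\Lambda^2$ and $\rho^*-\rho\le2\rho_0$. So (7) gives

$$\|y-z\|^2-t\le2RQ(\rho-\rho')+\eta/2+12\Lambda\alpha.$$

If $\rho^*>1-\rho_0$, then $2RQ(1-\rho)\le8\Lambda^2\rho_0\le t$. Otherwise $\rho^*-\rho\le\alpha$, and the identity $2RQ(1-\rho^*)=t-(R-Q)^2+6\Lambda\alpha$ gives $2RQ(1-\rho)\le t+O(\Lambda^2\alpha)$. Since $1-\rho\ge\rho_0$, both cases give (8) when $\alpha$ is small enough.

**Finding a target.** Consider a target $x$ at a filter step. Call $g$ *useful* if $A_g$ contains $x$, is kept, and is searched. We show that $g$ is useful with probability at least $e^{-E-\sigma/2}$.

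Work with the coupled Gaussian vector, and let $g_0$ be its projection on a plane containing $\hat x$ and $\hat z$. By part 3 of Lemma 7, with probability at least $e^{-E-\sigma/4}$ both $x$ and $z$ clear their perturbed thresholds and $\|g_0\|\le2\sqrt{C_1L/k}$. Here the last condition fails with probability only $e^{-2C_1L/k}$.

Condition on such a $g_0$. By (6), all but $4\tau|A'|$ of the directions $\hat y$ project on the plane with norm at most $5\alpha$. Each of these clears its perturbed threshold with conditional probability at most

$$\exp(-u^2+15\alpha C_1L/k+\sigma/20)\le e^{-u^2+\sigma/4}.$$

The expected number of points clearing that threshold is thus at most $2|A'|e^{-u^2+\sigma/4}$. By Markov's inequality, the size limit holds with conditional probability at least $1/2$. Subtracting the coupling error proves the claim.

By pairwise independence and Chebyshev's inequality, some filter vector is useful with probability at least $1-e^{-\sigma/2}$. Following $x$ through at most $k$ filter steps, we find it with probability at least $0.99$.

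**Space.** A point in a node enters at most one cluster child. In expectation it enters at most $O(1)Me^{-u^2+\sigma}\le e^{S\omega+3\sigma}$ filter children. There are $k$ filter steps, so the expected size of the structure is $|P|e^{(St+O(\eta))L}$.

**Time.** At depth $h$ put $\vartheta=1-h/k$. Define the *weight* of a point and the *mass* of a node by

$$\psi_h(y)=e^{-\vartheta L(\|y-z\|^2-t)_+},\qquad\mathcal M=\big(|A|e^{\vartheta tL}\big)^f\Big(1+\sum_{y\in A}\psi_h(y)\Big).$$

In any list that is scanned, at least half of the points have $\psi_h\ge e^{-\eta L}$. For $h=k$ this is trivial. For a leaf with $R\le r_0$ it follows from (7) and the test in step 2. For a remainder with $\Gamma\le\eta/4$ it follows from (7) and from (6) with $e=-\hat z$. So the work at a searched node is at most $e^{O(\eta)L}\mathcal M$.

A cluster child has no more mass than its parent. For a kept filter child, the first factor of the mass is multiplied by at most

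$$e^{-f(u^2+\omega)+\sigma}\le e^{-b^2+\sigma},$$

by part 1 of Lemma 7. For the second factor, (8) gives

$$\psi_{h+1}(y)\le\psi_h(y)\exp\Big(\omega\frac{(\rho-\rho')_+}{1-\rho}+\sigma\Big).$$

Part 2 of Lemma 7 cancels this growth. The second factors of the searched filter children of a shell therefore have expected sum at most $Me^{-w^2+2\sigma}\le2e^{b^2+3\sigma}$ times that of the parent.

Thus a filter step multiplies the expected total mass of searched nodes by at most $e^{5\sigma}$ per shell. This uses only that the seed at depth $h$ is independent of the nodes at that depth. The cluster steps contribute a factor at most $e^{2C_1HL/k}\le e^{\eta L}$, and the choices of shell contribute a constant. Including the roots, the expected query time is

$$\Psi(z)(|P|e^{tL})^fe^{O(\eta)L}.$$

**Removing the randomness.** Build the structure for each of the $e^{O(L)}$ seeds. Discard seeds whose size exceeds 100 times the expected bound. Set a time limit of 100 times the expected time bound, with $\Psi_0$ in place of $\Psi(z)$.

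We impose two kinds of tests on a seed. For each $z\in Z$ and each of its targets, the unrestricted search must find that target. For each $z\in Z$ with $\Psi(z)\le\Psi_0$, the search must finish within the limit. There are $e^{O(L)}$ tests. Each is computable, and each is passed by at least 97% of the remaining seeds.

By the Chernoff bound and conditional expectations, we can select $O(L)$ seeds such that each test is passed by more than three quarters of them. Store only these structures. A query runs all of them under the time limit. If at least half finish, it returns the union of their outputs, and otherwise it reports failure. All three properties follow. □

### 5.4 Combining the estimates

**Theorem 2** *Fix $S>1$. Given $n$ points in $\mathbb R^d$ and $\epsilon,\mu\in(0,1)$, one can deterministically build a data structure of size*

$$(d/\epsilon)^{O(1)}\mu^{-S}$$

*in time $n\log^2(2n)\,(d/\epsilon\mu)^{O(1)}$. For every $q\in\mathbb R^d$, it returns $\hat F$ with $|\hat F-F(q)|\le\epsilon(F(q)+\mu)$ in worst-case time*

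$$(d/\epsilon)^{O(1)}\mu^{-1/(12S)}.$$

*The implied constants depend only on $S$.*

*Proof.* Choose $S'\in(1,S)$ with $f=9/(112S')<1/(12S)$. Choose $\delta$ small in terms of the gaps in these inequalities, and then a smaller constant $\gamma>0$.

Apply Lemma 1 with $\xi=\epsilon\mu/4$. If $d/\epsilon\ge\mu^{-\gamma}$, or if $\mu$ exceeds a fixed constant, this coreset has size $(d/\epsilon)^{O(1)}$ and we simply scan it. Otherwise replace the data by the coreset. The assumptions of this section now hold, and it suffices to estimate the new $F$ with error $e^{-\delta L}(F+\mu)$.

Construct the projections of Lemma 4, and for each projection construct the samples of Lemma 6. For each $i,j\ge1$ with $i+j\le J$, apply Lemma 8 to the projected nonblank entries of $P_i$, with

$$t=j\delta,\qquad\eta=\delta,\qquad\Psi_0=e^{(\kappa+14\delta)L},$$

and with $S'$ in place of $S$. Store the original coordinates of the sampled points as well.

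To answer a query, do the following for each projection. Compute the rounded point $z$. For each level $j$, take the largest $i$ whose structure does not report failure. If there is none, take $i=0$ and scan $P_0$. Evaluate the sample sum in (3) with the exact kernel, and add over $j$. Finally, return the median over the projections.

Consider a projection satisfying (1). If $z\notin Z$, all the levels are empty and the estimate zero is accurate. Otherwise, let $s\le J$ be the largest integer with $F(q)\le e^{-s\delta L}$. Then

$$e^{-s\delta L}\le e^{\delta L}(F(q)+\mu).$$

Suppose that $j<s$ and $i=s-j$. By (4) and (2), the structure for this pair has

$$\begin{aligned}
\Psi(z)&\le1+N_i\sum_{j'=1}^{2J}\Big(2p_{j'}e^{(j-j'+1)\delta L}+e^{-i\delta L}\Big)+N_ie^{(j\delta-2)L}\\
&\le O(J)\,e^{(\kappa+13\delta)L}\le\Psi_0.
\end{aligned}$$

So it does not report failure. For every level, the chosen index therefore satisfies $i+j\ge s$, and Lemma 8 ensures that the sample sum is complete. Summing (3) over the levels, and including the points outside them, bounds the error by

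$$e^{-3\delta L}\big(F(q)+2Je^{-s\delta L}\big)+e^{-3L/2}\le e^{-\delta L}(F(q)+\mu).$$

At least two thirds of the projections satisfy (1), so the median has this accuracy too.

Since $(i+j)\delta\le1$, each search structure has size $e^{(S'+O(\kappa))L}$ and query time $e^{(f+O(\kappa))L}$. The time bound holds for every projection, whether or not it satisfies (1). The number of projections and the cost of handling $d$ coordinates contribute a factor $e^{(O(\gamma)+o(1))L}$. By the choices of $\delta$ and $\gamma$, the totals are at most $\mu^{-S}$ and $\mu^{-1/(12S)}$. After the initial coreset, all preprocessing takes time $e^{O(L)}$. □

Two such structures evaluate the double kernel conditional density estimator. The kernel average over the covariates is at least the joint kernel average. So for $\epsilon\le1/4$, their ratio has relative error $O(\epsilon)$ at every query whose joint average is at least $\mu$.

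## 6 Summary and future work

We have shown that deterministic error control for Gaussian kernel sums survives in high dimension. The cross-validated likelihood can be approximated in truly subquadratic time, provided the leave-one-out sums are at least inverse polynomial. After polynomial preprocessing, every density query can be answered with a smaller exponent than the published randomized methods achieve at the same space.

These are asymptotic results, and we report no experiments. The saving $\gamma$ in Theorem 1 is very small, and the preprocessing polynomial in Theorem 2 has very large degree. In particular, Theorem 1 does not match the randomized running time for a batch of $n$ queries. Closing that gap would seem to require certifying a sample without examining each query's neighbors. Our proofs also rely on the Gaussian kernel and do not cover the Epanechnikov kernel used by Holmes et al. (2007).
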